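\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\umu}{\underline{\smash{\mu}}}
\newcommand{\defn}[1]{\textit{#1}}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{{\tiny\tt arXiv:#1}}}
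\DeclareMathOperator{\ud}{ud}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Tor}{Tor}
\renewcommand{\phi}{\varphi}

\title{Unirationality for $\GL$-varieties with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A few tensors of bounded order, in any number of variables, can be written in terms of boundedly many others that behave like independent variables. We prove a form of this principle with polynomial bounds: $s$ tensors of order at most $d$ are a polynomial expression in $(2sm)^{c(d)}$ tensors, which can be treated as independent in every equation, of any degree, that involves $m$ vectors. Approximate equations are preserved as well. We deduce that the strong unirationality theorem of Bik, Draisma, Eggermont and Snowden holds with polynomially many parameters and with preimages of bounded norm. We also obtain a dimension-free B\'ezout theorem and norm-controlled decompositions of forms of small border strength, and we show that the minimal free resolution of $s$ forms, if it has length $p$, is extended from a polynomial ring in $(2sp)^{c(d)}$ variables.
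\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{s:intro}

\subsection{Overview}

We work over $\bC$. A \defn{$\GL$-variety} is, roughly, a family of varieties of tensors, one for each vector space, that is preserved by linear maps; see \S\ref{ss:setup}. Much of their theory expresses a principle made famous by Ananyan and Hochster \cite{ah}: any $s$ tensors of order at most $d$ can be written in terms of $R$ tensors that behave like independent variables, where $R$ does not depend on the underlying vector space. Its geometric form is the \emph{strong unirationality theorem} of Bik, Draisma, Eggermont and Snowden \cite[Theorem~7.1]{uni}. This presents every irreducible $\GL$-variety as the image of $B \times \bA^{\umu}$, with $B$ irreducible of finite dimension and $\bA^{\umu}$ a space of tuples of tensors.

These results have two limitations. The first concerns $R$. The bounds of Ananyan and Hochster are exponential in $s$ for quadrics, and far larger in higher degree \cite{ah2}. The proof in \cite{uni} uses noetherian induction and gives no bound on the length of $\umu$. The second concerns norms. A tensor of norm one has a preimage in $B \times \bA^{\umu}$, but the theorem says nothing about how large that preimage has to be.

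Our main result, Theorem~\ref{thm:model}, is a version of the principle in which $R$ is polynomial and norms are controlled. It implies the strong unirationality theorem with both improvements, by an argument that uses neither Laurent series nor resolution of singularities. We begin with two applications that can be stated without the language of $\GL$-varieties. Throughout the paper, $c$ denotes a positive constant that depends only on $d$ and may change from line to line.

\subsection{Application to systems of forms}

Let $f_1, \ldots, f_s$ be forms of positive degree at most $d$ in $S=\bC[x_1, \ldots, x_n]$. A \defn{model} of size $R$ consists of a polynomial ring $A$ in $R$ variables of positive degrees, homogeneous elements $F_1, \ldots, F_s \in A$, and a graded homomorphism $A \to S$ sending $F_i$ to $f_i$. The small subalgebra theorem of \cite{ah} provides a model with $A \to S$ flat and with size independent of $n$. Flatness implies that the $F_i$ and the $f_i$ have the same algebraic relations and the same free resolution. These two conclusions can be had with a much smaller model.

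\begin{theorem} \label{thm:forms}
Let $p$ be the projective dimension of $S/(f_1, \ldots, f_s)$.
\begin{enumerate}[(a)]
\item There is a model of size at most $(2s)^c$ for which $\bC[F_1, \ldots, F_s] \to \bC[f_1, \ldots, f_s]$ is an isomorphism.
\item There is a model of size at most $(2sp)^c$ for which, in addition, tensoring the minimal free resolution of $A/(F_1, \ldots, F_s)$ with $S$ gives the minimal free resolution of $S/(f_1, \ldots, f_s)$.
\end{enumerate}
\end{theorem}

By (a), a map from an affine space to a subvariety $Y \subset \bA^s$ given by forms of degree at most $d$ factors through a map $\bA^R \to Y$ with $R \le (2s)^c$, whatever the degree of $Y$. By (b), a Cohen--Macaulay ideal generated by $s$ such forms is a specialization of one in $(2s)^c$ variables with the same Betti table, since in that case $p \le s$. We do not claim that $A \to S$ is flat, and the theorem gives no new bound on $p$.

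\subsection{Application to border strength}

A form of degree $d \ge 2$ has \defn{strength} at most $r$ if it is a sum of $r$ products of two forms of positive degree. A limit of such forms has \defn{border strength} at most $r$. Strength can jump in a limit \cite{bbov}, and then the products in the approximating sums diverge and cancel one another. We show that polynomially many terms suffice to avoid this cancellation. The norm of a form is the Hilbert--Schmidt norm of the associated symmetric tensor.

\begin{theorem} \label{thm:strength}
A form $f$ of degree $d$ and border strength at most $r$, in any number of variables, can be written as
\begin{displaymath}
f=\sum_{i=1}^R g_i h_i \qquad \text{with} \qquad R \le (2r)^c, \qquad \sum_{i=1}^R \|g_i\| \, \|h_i\| \le (2r)^c \, \|f\|,
\end{displaymath}
where the $g_i$ and $h_i$ are forms of positive degree.
\end{theorem}

Without the bound on norms, Bik, Draisma, Lampert and Ziegler proved this with the better estimate $R=O_d(r^{d-1})$ \cite[Theorem~1.6]{bdlz}. The bound on norms is not obvious even when $f$ has strength $r$.

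\subsection{\texorpdfstring{$\GL$}{GL}-varieties} \label{ss:setup}

The letter $V$ always denotes a finite dimensional Hilbert space. A \defn{tensor of order $e$} on $V$ is a multilinear form $V^e \to \bC$. These form a space $\bT^e\{V\}$, which carries the Hilbert--Schmidt norm and a unitary action of the symmetric group $\fS_e$, given by $(\sigma \cdot t)(v_1, \ldots, v_e)=t(v_{\sigma(1)}, \ldots, v_{\sigma(e)})$. A \defn{format} is a list $\bd=(d_1, \ldots, d_s)$ of nonnegative integers. It is \defn{pure} if no entry is zero. We put $\bT^{\bd}\{V\}=\bigoplus_i \bT^{d_i}\{V\}$.

A \defn{closed $\GL$-subvariety} $X \subset \bT^{\bd}$ consists of Zariski closed sets $X\{V\} \subset \bT^{\bd}\{V\}$ that are preserved by pulling back along linear maps. These are the affine $\GL$-varieties of \cite{polygeom}, viewed as functors. That paper uses products $\bA^{\umu}$ of Schur functors as ambient spaces. The two choices are interchangeable, because $\bT^e$ is a sum of at most $e!$ Schur functors, and each Schur functor of degree $e$ occurs in it. As in \cite[\S 6.1]{uni}, $\ud(X)$ is the least $e$ for which $X$ is dominated by some $B \times \bT^{\be}$ with $B$ finite dimensional and all entries of $\be$ at most $e$.

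For $y \in \bT^{\bd}\{V\}$ and $u=(u_1, \ldots, u_m) \in V^m$, the \defn{restriction} $y|_u \in \bT^{\bd}\{\bC^m\}$ has entries $y_i(u_{a_1}, \ldots, u_{a_{d_i}})$. We call $X$ \defn{$m$-determined} if $y \in X\{V\}$ whenever $y|_u \in X\{\bC^m\}$ for all $u \in V^m$. By Draisma's noetherianity theorem \cite{draisma}, every $X$ is $m$-determined for some $m$; see Lemma~\ref{lem:determined}.

Let $\be$ be pure. By Schur--Weyl duality, the $i$th component of a morphism $\Psi \colon \bT^{\be} \to \bT^{\bd}$ is a linear combination of \defn{monomials}
\begin{displaymath}
z \mapsto \sigma \cdot (z_{j_1} \otimes \cdots \otimes z_{j_l}), \qquad e_{j_1}+\cdots+e_{j_l}=d_i, \quad \sigma \in \fS_{d_i}.
\end{displaymath}
These morphisms form a finite dimensional vector space $\cM(\be,\bd)$. We write $\|\Psi\|$ for the sum of the absolute values of the coefficients of $\Psi$.

Finally, let $h$ be a polynomial function on $\bT^{\bd}\{\bC^m\}$. Its \defn{weight} is its degree when the entries of a tensor of order $e$ are given degree $e$. For $y \in \bT^{\bd}\{V\}$ we put
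\begin{displaymath}
\|h\|_y=\big( \bE \, |h(y|_u)|^2 \big)^{1/2},
\end{displaymath}
where $u_1, \ldots, u_m$ are independent standard complex Gaussian vectors in $V$. This measures how far $y$ is from satisfying the equation $h$. The \defn{unit polydisc} in $\bT^{\be}\{\bC^m\}$ consists of the tuples whose entries all have absolute value at most one.

\subsection{Main results} \label{ss:main}

All of our results come from the following theorem.

\begin{thma}[Small model theorem] \label{thm:model}
Let $d,s \ge 1$ and $m \ge d$. There is a pure format $\be$ with at most
\begin{displaymath}
R=\big( d! \, (m+1)^d \, s \big)^{2^{d-1}}
\end{displaymath}
entries, all at most $d$, that has the following property. For every $V$ and every tuple $y \in \bT^{\bd}\{V\}$ of at most $s$ tensors of order at most $d$, there exist $\Psi \in \cM(\be,\bd)$ and $z \in \bT^{\be}\{V\}$ such that:
\begin{enumerate}[(a)]
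\item We have $y=\Psi(z)$, and $\|z_j\| \le 1$ for all $j$.
\item The sets $\{y|_u : u \in V^m\}$ and $\Psi(\bT^{\be}\{\bC^m\})$ have the same Zariski closure.
\item For $D \ge 1$, every polynomial $h$ on $\bT^{\bd}\{\bC^m\}$ of weight at most $D$ satisfies
\begin{displaymath}
|h(\Psi(\zeta))| \le (2smD)^{cD} \, \|h\|_y
\end{displaymath}
for all $\zeta$ in the unit polydisc of $\bT^{\be}\{\bC^m\}$.
\end{enumerate}
\end{thma}

Part (b) says that each equation in $m$ vectors satisfied by $y$ remains true when the $z_j$ are replaced by arbitrary tensors. Part (c) says the same for approximate equations, with an error proportional to the original one, however small that was.

In the remaining theorems, $\bd$ is a format with $s \ge 1$ entries, all at most $d$, and $X$ is a closed $\GL$-subvariety of $\bT^{\bd}$.

\begin{thma}[Unirationality with bounds] \label{thm:uni}
Let $X$ be irreducible and let $m \ge 1$. Suppose that either
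\begin{enumerate}[(i)]
\item $X$ is $m$-determined, or
\item $X$ is the image closure of a morphism $\phi \colon B_0 \times \bT^{\br} \to \bT^{\bd}$, where $B_0$ is an irreducible affine variety and $\br$ is a pure format with at most $m$ entries.
\end{enumerate}
Then there are a pure format $\be$ with at most $(2sm)^c$ entries, all at most $\ud(X)$, and an irreducible closed subvariety $B \subset \cM(\be,\bd)$ of dimension at most $(2sm)^c$, such that evaluation defines a surjection
\begin{displaymath}
B \times \bT^{\be} \to X.
\end{displaymath}
Moreover, for every $V$, each $x \in X\{V\}$ can be written as $\Theta(z)$ with
\begin{displaymath}
\Theta \in B, \qquad \|\Theta\| \le (2sm)^c \, \|x\|, \qquad \|z_j\| \le 1 \text{ for all $j$}.
\end{displaymath}
\end{thma}

Noetherianity implies that the number of irreducible components of $X\{V\}$ is bounded as $V$ varies. We obtain a singly exponential bound, as in the classical B\'ezout inequality.

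\begin{thma}[Dimension-free B\'ezout theorem] \label{thm:bezout}
Suppose that $X$ is cut out by polynomials of degree at most $\delta$, where $\delta \ge 2$. Then $X\{V\}$ has at most $\delta^{(s\delta)^c}$ irreducible components, for every $V$.
\end{thma}

For secant varieties and their relatives, $B$ can be replaced by an affine space.

\begin{thma}[Image closures are images] \label{thm:image}
Suppose that all entries of $\bd$ equal $d$, and that $X$ is the image closure of a morphism $\bT^{\br} \to \bT^{\bd}$, where $\br$ has $r \ge 1$ entries. Then $X$ is the image of a morphism $\bT^{\be} \to \bT^{\bd}$, where $\be$ has at most $(2rs)^c$ entries. Here $\br$ and $\be$ need not be pure.
\end{thma}

For example, each irreducible component of the locus of border strength at most $r$ is exactly the image of a polynomial map with $(2r)^c$ scalar and tensor inputs. This sharpens \cite[Theorem~1.1]{uni}.

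\begin{remark}
With a far larger $R$, parts (a) and (b) of Theorem~\ref{thm:model} can be obtained by decomposing $y$ into tensors of high strength and using the universality of such tensors \cite{kazi,bdde}. Polynomial bounds were known for other weakenings of that decomposition. Lampert and Ziegler \cite{lz} place given polynomials in a small ideal rather than a small subalgebra, and Moshkovitz and Woodruff \cite{mw} find a small subalgebra whose generators are weakly equidistributed over a finite field. For a form of small border strength, \cite[Theorem~1.7]{bdlz} gives a subalgebra of polynomial size, but does not assert that the equations of the form survive when the generators are made independent. Algorithms for parametrizing $\GL$-varieties were given in \cite{bdv}. On the analytic side, the closest results are the structure theorems for Gaussian polynomials in \cite{kane,ds,jones}. They produce nearly independent generators and allow an additive error, whereas the error in (c) is relative.
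\end{remark}

\subsection{Sketch of proof} \label{ss:sketch}

The usual proof of the principle decomposes tensors until the remaining ones have very high strength. The strength required depends on the number of tensors, which keeps growing, and this feedback is what makes the bounds large. We never make the new tensors strong, and we treat each order only once. There are three steps.

\textit{(a) Differentiating an equation.} Suppose that $h(y|_u)=0$ for all $u$. Differentiating $d$ times in $u$ expresses a linear combination of the top order tensors of $y$ through products of lower order tensors. The coefficients of this combination are the partial derivatives of $h$. This computation is the key step in \cite{draisma}, and it is also used in \cite{bde,bdlz}. Two features matter for us. The number of lower order tensors depends on $m$ but not on the degree of $h$. And if $\|h\|_y$ is only small, the expression holds up to an error of comparable size.

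\textit{(b) Choosing the products.} The linear combinations in question lie in a space of dimension at most $s \cdot d!$. A maximal determinant argument therefore gives one small space $N$ of products that works for all $h$ simultaneously. We project the top order tensors to $N$ and make the residuals into new variables. By (a), differentiating with respect to these variables increases $\|h\|_y$ by at most a bounded factor. Taylor's formula then allows us to replace them by arbitrary tensors. Only tensors of lower order remain, and after $d$ rounds we have Theorem~\ref{thm:model}.

\textit{(c) Passing to the limit.} Suppose that $x=\lim \phi(y_k)$, where the $y_k$ may diverge. Write $y_k=\Psi_k(z_k)$ as in Theorem~\ref{thm:model}. The $\Psi_k$ may diverge too, but part (c) of the theorem shows that the composites $\phi \circ \Psi_k$ stay bounded. Hence $x=\Theta(z)$, where $\Theta$ lies in the closure of $\{\phi \circ \Psi\}$. This closure is irreducible, because $\Psi$ ranges over a vector space. It is the variety $B$ of Theorem~\ref{thm:uni}.

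\subsection{Notation}

The following symbols are used throughout:
\begin{description}[align=right,labelwidth=2.2cm,leftmargin=!]
\item[$c$] a constant depending only on $d$
\item[$\bT^{\bd}$] the $\GL$-variety of tuples of tensors of format $\bd$
\item[$y|_u$] the restriction of $y$ to the vectors $u_1, \ldots, u_m$
\item[$\|h\|_y$] the Gaussian $L^2$-norm of $u \mapsto h(y|_u)$
\item[$\cM(\be,\bd)$] the space of morphisms $\bT^{\be} \to \bT^{\bd}$
\item[$\cM_{\be}(X)$] the subvariety of morphisms with image in $X$
\end{description}

\section{Background} \label{s:bg}

This section collects the results that we quote, together with a few easy lemmas.

\subsection{\texorpdfstring{$\GL$}{GL}-varieties}

A closed $\GL$-subvariety $X$ is also an affine scheme, the inverse limit of the $X\{\bC^n\}$, and extension by zero embeds each $X\{\bC^n\}$ in it. We use three facts about these schemes.
\begin{itemize}
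\item $X$ is the zero locus of the $\GL$-orbits of finitely many polynomials \cite{draisma}.
\item The image of a morphism of $\GL$-varieties is a finite union of locally closed $\GL$-stable sets \cite[Theorem~7.13]{polygeom}.
\item If $X$ is the image closure of $\phi$, then $X\{V\}$ is the image closure of $\phi\{V\}$ \cite[Proposition~2.1]{uni}. In particular, $\dim X\{\bC^n\}=O(n^{\ud(X)})$.
\end{itemize}

\begin{lemma} \label{lem:surj}
If $\phi \colon Y \to X$ is a morphism of affine $\GL$-varieties and $\phi\{V\}$ is surjective for all $V$, then $\phi$ is surjective.
\end{lemma}

\begin{proof}
Otherwise the complement of the image contains $Z \setminus Z'$ for some closed $\GL$-subvarieties $Z' \subsetneq Z$ of $X$. Choose a function that vanishes on $Z'$ but not on $Z$. It involves finitely many basis vectors, so it is nonzero at a point of some $Z\{\bC^n\}$. That point lies in $Z \setminus Z'$ and in the image of $\phi$, a contradiction.
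\end{proof}

\begin{lemma} \label{lem:determined}
Let the entries of $\bd$ be at most $d$. Every closed $\GL$-subvariety $X \subset \bT^{\bd}$ is $m$-determined for all large $m$. If $X$ is cut out by polynomials of degree at most $\delta$, then it is $d\delta$-determined.
\end{lemma}

\begin{proof}
If $X$ is cut out by the orbits of polynomials on $\bT^{\bd}\{\bC^m\}$, then it is $m$-determined. This gives the first claim. For the second, the polynomials of degree at most $\delta$ vanishing on $X$ are spanned by eigenvectors for the diagonal torus. Each of these involves at most $d\delta$ basis vectors, and a permutation moves them to the first $d\delta$.
\end{proof}

\subsection{Mapping spaces}

Let $\be$ be a pure format with at most $R$ entries, and let $\bd$ have $s$ entries, all at most $d$. Counting monomials gives
\begin{equation} \label{eq:dimM}
\dim \cM(\be,\bd) \le s \cdot d! \, (R+1)^d.
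\end{equation}
For $X \subset \bT^{\bd}$, the morphisms with image in $X$ form a closed subvariety $\cM_{\be}(X)$ of $\cM(\be,\bd)$. This is the mapping space of \cite[\S 2.6]{polygeom}.

\begin{lemma} \label{lem:cauchy}
Let $m \ge d$ and $\Psi \in \cM(\be,\bd)$. Suppose that all entries of $\Psi(\zeta)$ are at most $C$ in absolute value, for all $\zeta$ in the unit polydisc of $\bT^{\be}\{\bC^m\}$. Then all coefficients of $\Psi$ are at most $C$ in absolute value.
\end{lemma}

\begin{proof}
The entry of $\Psi_i(\zeta)$ with index $(1, 2, \ldots, d_i)$ is a polynomial in the entries of $\zeta$. Distinct monomials of $\Psi_i$ contribute distinct monomials to it. Now apply Cauchy's estimate.
\end{proof}

\begin{lemma} \label{lem:ud}
A morphism $\Theta \in \cM_{\be}(X)$ does not depend on its inputs of order greater than $\ud(X)$.
\end{lemma}

\begin{proof}
Suppose that $\Theta_i$ depends on the $j$th input, which has order $e$. Differentiate $\Theta_i$ at $z \in \bT^{\be}\{W\}$, moving the $j$th input in a direction $\zeta$, and evaluate the result at vectors $v_1, \ldots, v_{d_i}$. This gives
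\begin{displaymath}
\sum_{K} (a_K \cdot \zeta)\big( (v_k)_{k \in K} \big),
\end{displaymath}
where $K$ runs over the sets of $e$ slots, and $a_K \in \bC[\fS_e]$ depends on $z$ and on the $v_k$ with $k \notin K$. Since the derivative is not identically zero, we can choose these data so that some $a_K$ is nonzero.

Now take $\zeta \in \bT^e\{\bC^n\}$, extend $z$ and $\zeta$ by zero to $W \oplus \bC^n$, and add $\zeta$ to $z_j$. Apply $\Theta_i$, insert $v_k$ in each slot $k \notin K$, and restrict the slots in $K$ to $\bC^n$. The result is $a_K \cdot \zeta$. Since $\bT^e\{\bC^n\}$ contains $\binom{n}{e}$ copies of the regular representation of $\fS_e$, we get $\dim X\{W \oplus \bC^n\} \ge \binom{n}{e}$. Thus $e \le \ud(X)$.
\end{proof}

\subsection{Gaussian polynomials}

Give $V^m$ the standard complex Gaussian measure, so that each coordinate has mean square one, and write $\|\cdot\|_q$ for the $L^q$-norm. Let $H$ be a holomorphic polynomial of degree at most $D$ on $V^m$. The monomials $u^{\gamma}$ are orthogonal, with squared norm $\gamma!$. Summing over all first partial derivatives $\partial$, we therefore have
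\begin{equation} \label{eq:bernstein}
\sum_{\partial} \|\partial H\|_2^2 \le D \, \|H\|_2^2.
\end{equation}
Hypercontractivity \cite[Chapter~5]{janson} gives
\begin{equation} \label{eq:hyper}
\|H\|_q \le q^{D/2} \, \|H\|_2 \qquad \text{for } q \ge 2.
\end{equation}
For $t \in \bT^e\{V\}$, Wick's formula expresses $\bE\,|t(u_{a_1}, \ldots, u_{a_e})|^2$ as the sum of $\langle \sigma \cdot t, t \rangle$ over the permutations $\sigma$ that fix $(a_1, \ldots, a_e)$. Hence
\begin{equation} \label{eq:wick}
\bE\,|t(u_{a_1}, \ldots, u_{a_e})|^2 \le e! \, \|t\|^2.
\end{equation}
Lastly, for each $D$ there is a probability measure on a finite set $\Omega \subset V^m$ that has the same moments as the Gaussian measure up to degree $2D$, in the real and imaginary parts of the coordinates. A product of Gauss--Hermite quadrature rules will do. We call $\Omega$ a \defn{quadrature set} of degree $2D$. Its size will not matter.

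\section{Removing the top order} \label{s:top}

\subsection{Statement of results}

In this section we carry out steps (a) and (b) of \S\ref{ss:sketch}. The outcome is the following.

\begin{proposition} \label{prop:step}
Let $m \ge d \ge 1$ and $s, D_0 \ge 1$. Let $y \in \bT^{\bd}\{V\}$ be a tuple of at most $s$ tensors with orders in $\{1, \ldots, d\}$. There exist:
\begin{itemize}
\item a tuple $z$ of at most $s$ tensors on $V$, of order $d$ and norm at most one,
\item a tuple $w$ of at most $d!\,(m+1)^d s^2$ tensors on $V$, with orders in $\{1, \ldots, d-1\}$, and
\item a morphism $\Phi$ with $y=\Phi(z,w)$,
\end{itemize}
such that the following holds. If $1 \le D \le D_0$ and $h$ is a polynomial on $\bT^{\bd}\{\bC^m\}$ of weight at most $D$, then for each $\zeta$ in the unit polydisc, the polynomial $h_{\zeta}=h(\Phi(\zeta,-))$ has weight at most $D$ and satisfies
\begin{displaymath}
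\|h_{\zeta}\|_w \le (2smD)^{cD} \, \|h\|_y.
\end{displaymath}
\end{proposition}

Neither bound involves $D_0$. This will allow us to let $D_0$ tend to infinity later.

Let $y_1, \ldots, y_r$ be the tensors of order $d$ in $y$. If $r=0$ we take $w=y$, so assume $r \ge 1$. Let $U=\bC[\fS_d]^r$, with orthonormal basis $(\sigma,i)$ and with $\fS_d$ acting by left multiplication. For any space $W$, we identify an $r$-tuple $\eta$ of tensors of order $d$ on $W$ with the equivariant linear map
\begin{displaymath}
\eta \colon U \to \bT^d\{W\}, \qquad (\sigma,i) \mapsto \sigma \cdot \eta_i.
\end{displaymath}
We write $L \colon U \to \bT^d\{V\}$ for the map attached to $(y_1, \ldots, y_r)$.

\subsection{Differentiating an equation}

Fix $u \in V^m$. Let $W_u$ be the list of all tensors with order in $\{1, \ldots, d-1\}$ that arise from a tensor in $y$ by inserting vectors from $u$ into some of its slots, possibly none. This list has at most $s(m+1)^d$ members, and it contains the tensors in $y$ of order less than $d$. Let $N_u \subset \bT^d\{V\}$ be the span of all monomials of order $d$ in the members of $W_u$. This subspace is stable under $\fS_d$. It is zero if $d=1$.

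For $i \le r$ and $J \in [m]^d$, let $Y_{i,J}$ be the coordinate on $\bT^{\bd}\{\bC^m\}$ giving the $J$th entry of the $i$th tensor. For $I \in [m]^d$, put $I\sigma=(I_{\sigma(1)}, \ldots, I_{\sigma(d)})$. To a polynomial $h$ on $\bT^{\bd}\{\bC^m\}$ we attach the $U$-valued polynomials
\begin{displaymath}
G_I=\sum_{\sigma \in \fS_d} \sum_{i=1}^r \frac{\partial h}{\partial Y_{i,I\sigma}} \cdot (\sigma,i).
\end{displaymath}
Put $H(u)=h(y|_u)$. Define a tensor $\nabla_I H(u) \in \bT^d\{V\}$ by
\begin{displaymath}
\nabla_I H(u)(v_1, \ldots, v_d)=\frac{\partial^d}{\partial t_1 \cdots \partial t_d} H(u(t)) \Big|_{t=0},
\qquad u(t)_a=u_a+\sum_{k \,:\, I_k=a} t_k v_k.
\end{displaymath}

\begin{lemma} \label{lem:chain}
We have $\nabla_I H(u)-L(G_I(y|_u)) \in N_u$.
\end{lemma}

\begin{proof}
The chain rule writes $\nabla_I H(u)$ as a sum over the set partitions of $[d]$. The term for a given partition is a linear combination of products, with coefficients that do not involve the $v_k$. Each product has one factor for each block $K$, namely the derivative of an entry of $y|_{u(t)}$ with respect to the $t_k$ with $k \in K$. Such a factor is a sum of values of a tensor in $y$, in which each $v_k$ with $k \in K$ occupies one slot and vectors from $u$ occupy the others. The partitions with at least two blocks therefore contribute an element of $N_u$.

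For the partition with one block, only tensors of order $d$ contribute. For $i \le r$, the derivative of the $J$th entry of $y_i|_{u(t)}$ with respect to $t_1, \ldots, t_d$ is the sum of $(\sigma \cdot y_i)(v_1, \ldots, v_d)$ over the $\sigma$ with $I\sigma=J$. Multiplying by $(\partial h/\partial Y_{i,J})(y|_u)$ and summing over $i$ and $J$ gives $L(G_I(y|_u))$.
\end{proof}

\subsection{Choosing the products}

The space $N_u$ varies with $u$, and we need a single small space that does as well as all of them. The next lemma provides one. Its proof is the classical construction of an Auerbach basis.

\begin{lemma} \label{lem:auerbach}
Let $L$ be a linear map from a vector space $U$ of dimension $k \ge 1$ to a finite dimensional Hilbert space, and let $(N_u)_{u \in \Omega}$ be a finite nonempty family of subspaces of the target. There are $\omega_1, \ldots, \omega_k \in \Omega$ such that $N=N_{\omega_1}+\cdots+N_{\omega_k}$ satisfies
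\begin{displaymath}
\dist(La,N) \le k \cdot \dist(La,N_u) \qquad \text{for all $a \in U$ and $u \in \Omega$.}
\end{displaymath}
\end{lemma}

\begin{proof}
Each $q_u(a)=\dist(La,N_u)$ is a seminorm on $U$. Let $U_0$ be the sum of their kernels. Choose a basis $a_1, \ldots, a_l$ of $U_0$ and $\omega_1, \ldots, \omega_l \in \Omega$ with $q_{\omega_i}(a_i)=0$. Let $Q$ be the union of the sets $\{q_u \le 1\}$. As $\Omega$ is finite, the image of $Q$ in $U/U_0$ is compact, and it spans. Choose $a_{l+1}, \ldots, a_k \in Q$ whose images have a determinant of maximal absolute value, and for $i>l$ choose $\omega_i$ with $q_{\omega_i}(a_i) \le 1$.

Let $a \in Q$ and write $a=\sum_i t_i a_i$. By Cramer's rule and maximality, $|t_i| \le 1$ for $i>l$. We have $La_i \in N$ for $i \le l$, and $\dist(La_i,N) \le 1$ for $i>l$. Hence $\dist(La,N) \le k$. The lemma follows by scaling $a$.
\end{proof}

Apply the lemma with $\Omega$ a quadrature set of degree $2D_0$, and with $k=r \cdot d!$. Let $w$ be the concatenation of the lists $W_{\omega_1}, \ldots, W_{\omega_k}$. It has at most $d!\,(m+1)^d s^2$ members. Let $\Pi$ be the orthogonal projection onto $N$, which is $\fS_d$-equivariant. By the definition of $N$, there is a morphism $P$ with
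\begin{displaymath}
(\Pi y_1, \ldots, \Pi y_r)=P(w).
\end{displaymath}
Next take the polar decomposition
\begin{displaymath}
(1-\Pi) L=z \circ \tau,
\end{displaymath}
where $\tau \colon U \to U$ is positive semidefinite and $z \colon U \to \bT^d\{V\}$ is a partial isometry. Both factors are equivariant, because $\fS_d$ acts unitarily. Thus $z$ is an $r$-tuple of tensors of order $d$ and norm at most one. Moreover,
\begin{equation} \label{eq:tau}
\|\tau a\|=\dist(La,N) \le k \cdot \dist(La,N_u) \qquad \text{for $a \in U$ and $u \in \Omega$.}
\end{equation}
Define $\Phi(\zeta,w')$ as follows. Its first $r$ components are $P(w')+\zeta \circ \tau$. Its other components are the members of $w'$ in the positions where the lower order tensors of $y$ occur in $w$. Then $\Phi$ is a morphism and $y=\Phi(z,w)$.

\subsection{Proof of Proposition~\ref{prop:step}}

Let $\alpha=(i,J)$ run over $[r] \times [m]^d$, and let $\xi_{\alpha}$ be the corresponding standard basis vector in the space of $r$-tuples of tensors of order $d$ on $\bC^m$. Write $\partial_{\alpha} h$ for the derivative of $h$ as its first $r$ arguments move in the direction $\xi_{\alpha} \circ \tau$. The following is the key estimate.

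\begin{lemma} \label{lem:derivative}
If $h$ has weight at most $D \le D_0$, then $\|\partial_{\alpha} h\|_y \le k D^{d/2} \, \|h\|_y$.
\end{lemma}

\begin{proof}
By \eqref{eq:tau} and Lemma~\ref{lem:chain}, for all $u \in \Omega$ we have
\begin{displaymath}
\|\tau G_I(y|_u)\|^2 \le k^2 \, \|\nabla_I H(u)\|^2.
\end{displaymath}
Both sides are real polynomials in $u$ of degree at most $2D_0$, so their Gaussian expectations satisfy the same inequality. The entries of $\nabla_I H$ are partial derivatives of $H$ of order $d$, taken along distinct sequences of coordinates. Applying \eqref{eq:bernstein} $d$ times, we get
\begin{equation} \label{eq:grad}
\bE\,\|\tau G_I(y|_u)\|^2 \le k^2 D^d \, \|h\|_y^2.
\end{equation}

For any $r$-tuple $\eta$ on $\bC^m$, the $I$th entry of the tensor $\eta(G_I)$ is
\begin{displaymath}
\sum_{\sigma,i} \frac{\partial h}{\partial Y_{i,I\sigma}} \, (\eta_i)_{I\sigma}.
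\end{displaymath}
The sum of these over $I$ is $d!$ times the derivative of $h$ in the direction $\eta$. Taking $\eta=\xi_{\alpha} \circ \tau$ with $\alpha=(i,J)$ gives
\begin{displaymath}
\partial_{\alpha} h=\frac{1}{d!} \sum_{\sigma \in \fS_d} (\tau G_{J\sigma^{-1}})_{(\sigma,i)}.
\end{displaymath}
So $\partial_{\alpha} h$ is an average of coordinates of the vectors $\tau G_I$, and the lemma follows from \eqref{eq:grad}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Each entry of a component of $\Phi(\zeta,-)$ of order $e$ is a polynomial of weight at most $e$. Hence $h_{\zeta}$ has weight at most $D$.

Morphisms commute with restriction, so $y|_u=\Phi(z|_u,w|_u)$. Thus $\Phi(\zeta,w|_u)$ is obtained from $y|_u$ by adding $(\zeta-z|_u) \circ \tau$ to the first $r$ components. Let $b_{\alpha}(u)$ be the entries of $\zeta-z|_u$. Taylor's formula gives
\begin{equation} \label{eq:taylor}
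h_{\zeta}(w|_u)=\sum_{j=0}^{D} \frac{1}{j!} \sum_{\alpha_1, \ldots, \alpha_j} (\partial_{\alpha_1} \cdots \partial_{\alpha_j} h)(y|_u) \, b_{\alpha_1}(u) \cdots b_{\alpha_j}(u).
\end{equation}
Differentiation does not raise the weight, so Lemma~\ref{lem:derivative} can be iterated. Together with \eqref{eq:hyper}, it bounds the $L^4$-norm of the first factor in a term of \eqref{eq:taylor} by $2^D (kD^{d/2})^j \|h\|_y$. By \eqref{eq:wick} and \eqref{eq:hyper}, for $1 \le j \le D$ we have
\begin{displaymath}
\|b_{\alpha}\|_{4j} \le (4D)^{d/2} (1+\sqrt{d!}).
\end{displaymath}
There are $rm^d$ indices $\alpha$. H\"older's inequality now gives
\begin{displaymath}
\|h_{\zeta}\|_w \le 2^D \sum_{j=0}^D \frac{\Lambda^j}{j!} \, \|h\|_y \le 3 (2\Lambda)^D \, \|h\|_y,
\qquad \Lambda=rm^d \cdot kD^{d/2} \cdot (4D)^{d/2}(1+\sqrt{d!}).
\end{displaymath}
Since $r \le s$ and $k \le s \cdot d!$, this is the required bound.
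\end{proof}

\section{Proofs of the main theorems} \label{s:main}

\subsection{Small models}

We iterate Proposition~\ref{prop:step}, and then remove $D_0$ by compactness.

\begin{proof}[Proof of Theorem~\ref{thm:model}]
The tensors of order zero in $y$ are scalars. We take them as constant components of $\Psi$ and substitute them into $h$. We may thus assume that $\bd$ is pure.

Put $\kappa=d!\,(m+1)^d$. Define $s_d=s$ and $s_{e-1}=\kappa s_e^2$, so that $\kappa s_e=(\kappa s)^{2^{d-e}}$. Let $\be$ consist of $s_e$ copies of $e$ for each $1 \le e \le d$. Since $\kappa \ge d$, it has at most $R$ entries.

Fix $D_0 \ge d$. Apply Proposition~\ref{prop:step} to $y$. Then apply it to the resulting tuple $w$, with $d-1$ in place of $d$, and continue. The round for order $e$ starts with at most $s_e$ tensors. It produces at most $s_e$ tensors $z_j$ of order $e$, which we pad with zeros. After $d$ rounds the tuple $w$ is empty, and composing the morphisms $\Phi$ gives $\Psi \in \cM(\be,\bd)$ and $z$ satisfying (a).

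Let $h$ have weight at most $D \le D_0$, and let $\zeta$ lie in the unit polydisc. Substituting the components of $\zeta$ one order at a time turns $h$ into the constant $h(\Psi(\zeta))$. By the proposition,
\begin{displaymath}
|h(\Psi(\zeta))| \le \prod_{e=1}^d (2s_emD)^{cD} \cdot \|h\|_y.
\end{displaymath}
Since $s_e \le (2sm)^c$, this proves (c) for $D \le D_0$.

Now let $D_0 \to \infty$. The tuples $z$ are bounded. So are the morphisms $\Psi$, by Lemma~\ref{lem:cauchy} and by (c) applied to the coordinate functions with $D=d$. A limit point of the pairs $(\Psi,z)$ satisfies (a), and satisfies (c) for every $D$.

It remains to prove (b). Each $y|_u=\Psi(z|_u)$ lies in the image of $\Psi$. Conversely, if $h$ vanishes on all $y|_u$, then $\|h\|_y=0$. By (c), $h \circ \Psi$ vanishes on the unit polydisc, and hence everywhere.
\end{proof}

\subsection{Unirationality}

We first pass from equations to a parametrization whose base may be reducible.

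\begin{proposition} \label{prop:reducible}
Let $\bd$ have $s$ entries, all at most $d$, and let $X \subset \bT^{\bd}$ be $m$-determined, with $m \ge d$. Let $\be$ be the format in Theorem~\ref{thm:model}. Then evaluation $\cM_{\be}(X) \times \bT^{\be}\{V\} \to X\{V\}$ is surjective for every $V$.
\end{proposition}

\begin{proof}
Write $y \in X\{V\}$ as $\Psi(z)$, as in Theorem~\ref{thm:model}. By part (b) of that theorem, $\Psi$ maps $\bT^{\be}\{\bC^m\}$ into $X\{\bC^m\}$. Since $X$ is $m$-determined and $\Psi$ commutes with restriction, $\Psi \in \cM_{\be}(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uni}]
\textit{\textbf{Step 1:} reduction to case (ii).} Suppose that $X$ is $m$-determined. We may increase $m$ so that $m \ge d$. Let $\br$ be the format provided by Proposition~\ref{prop:reducible}. Then $X$ is the union of the image closures of the $B_0 \times \bT^{\br}$, where $B_0$ runs over the irreducible components of $\cM_{\br}(X)$. As $X$ is irreducible, it equals one of them. So (ii) holds, with $(2sm)^c$ in place of $m$.

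\textit{\textbf{Step 2:} the variety $B$.} Assume (ii). For $b \in B_0$, let $\phi_b \in \cM(\br,\bd)$ be the corresponding morphism. An input of order greater than $d$ cannot occur in $\phi_b$, so we may assume that all entries of $\br$ are at most $d$. Let $\be$ be the format that Theorem~\ref{thm:model} provides for $m$ tensors of order at most $d$ and restrictions to $d$ vectors. It has at most $(2m)^c$ entries. Let $B$ be the image closure of
\begin{equation} \label{eq:B}
B_0 \times \cM(\be,\br) \to \cM(\be,\bd), \qquad (b,\Psi) \mapsto \phi_b \circ \Psi.
\end{equation}
Then $B$ is irreducible and contained in $\cM_{\be}(X)$. Its dimension is at most $(2sm)^c$, by \eqref{eq:dimM}.

\textit{\textbf{Step 3:} bounded preimages.} Let $x \in X\{V\}$. The image of $\phi\{V\}$ is constructible and Zariski dense in $X\{V\}$, so it is dense in the Euclidean topology. Thus $x$ is the limit of a sequence $x_k=\phi_{b_k}(y_k)$. Write $y_k=\Psi_k(z_k)$ as in Theorem~\ref{thm:model}, and put $\Theta_k=\phi_{b_k} \circ \Psi_k$. Then $\Theta_k \in B$ and $x_k=\Theta_k(z_k)$.

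Let $h$ be one of the entries of $\phi_{b_k}$, regarded as a polynomial on $\bT^{\br}\{\bC^d\}$. It has weight at most $d$, and $h(y_k|_u)$ is an entry of $x_k|_u$. So \eqref{eq:wick} gives $\|h\|_{y_k} \le \sqrt{d!}\,\|x_k\|$. By Theorem~\ref{thm:model}(c), the entries of $\Theta_k$ are at most $(2m)^c \|x_k\|$ in absolute value on the unit polydisc. Lemma~\ref{lem:cauchy} and \eqref{eq:dimM} then give
\begin{displaymath}
\|\Theta_k\| \le (2sm)^c \, \|x_k\|.
\end{displaymath}
A subsequence of $(\Theta_k,z_k)$ therefore converges to some $(\Theta,z)$. We have $\Theta \in B$ and $x=\Theta(z)$, and the required bounds on norms hold.

By Lemma~\ref{lem:ud}, no element of $B$ depends on an input of order greater than $\ud(X)$. We delete those entries from $\be$. Finally, $B \times \bT^{\be} \to X$ is surjective as a map of schemes, by Lemma~\ref{lem:surj}.
\end{proof}

\begin{example}
The exponent in Theorem~\ref{thm:uni} has to grow with $d$. Let $d \ge 2$, and let $X \subset \bT^d$ consist of the tensors
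\begin{displaymath}
\sum_{i_2, \ldots, i_d=1}^k \ell_{i_2, \ldots, i_d} \otimes x_{2,i_2} \otimes \cdots \otimes x_{d,i_d},
\end{displaymath}
where all factors are linear forms. Then $X$ is irreducible and $\ud(X)=1$. It is cut out by minors of size $k+1$ of the flattenings along the slots $2, \ldots, d$, so it is $d(k+1)$-determined. Since $\dim X\{\bC^n\} \ge k^{d-1} n$ for $n \ge k$, the format $\be$ needs at least $k^{d-1}$ entries. Our proof gives an exponent of size $2^{O(d)}$ for the number of entries, and we do not know its true growth.
\end{example}

\subsection{Counting components}

Proposition~\ref{prop:reducible} reduces Theorem~\ref{thm:bezout} to the classical inequality.

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
By Lemma~\ref{lem:determined}, Proposition~\ref{prop:reducible} applies with $m=d\delta$. So $X\{V\}$ has at most as many irreducible components as $\cM_{\be}(X)$. For fixed $z$, the tuple $\Psi(z)$ is linear in $\Psi$. Hence $\cM_{\be}(X)$ is cut out by polynomials of degree at most $\delta$, in a vector space of dimension $N \le (s\delta)^c$. A closed subset of $\bA^N$ cut out by any number of such polynomials has at most $\delta^N$ irreducible components \cite[Proposition~2.3]{hs}.
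\end{proof}

\subsection{Image closures}

The construction \eqref{eq:B} shows that $B$ is unirational whenever $B_0$ is. We combine this with a theorem of Arzhantsev, Kaliman and Zaidenberg \cite[Theorem~1.7]{akz}: a complete unirational variety of dimension $n$ admits a surjective morphism from $\bA^{n+1}$.

\begin{proof}[Proof of Theorem~\ref{thm:image}]
Apply case (ii) of Theorem~\ref{thm:uni}, with $B_0$ the affine space of the inputs of order zero. The resulting $B$ is unirational. It is also a cone. Indeed, multiplying each component of $\Psi$ of order $e$ by $t^e$ multiplies $\phi_b \circ \Psi$ by $t^d$.

We may assume that $B \ne \{0\}$. Put $n=\dim B$. By the theorem just quoted, there is a surjection $\bA^n \to \bP(B)$. Line bundles on $\bA^n$ are trivial, so it lifts to a morphism $\pi \colon \bA^n \to B \setminus \{0\}$. The map $\bA^1 \times \bA^n \to B$ given by $(t,a) \mapsto t\pi(a)$ is then surjective. Hence so is $\bA^{n+1} \times \bT^{\be} \to X$, and this map has at most $(2rs)^c$ inputs.
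\end{proof}

\section{Proofs of the applications} \label{s:app}

We identify a form with its symmetric tensor. A tensor $t$ determines the form $v \mapsto t(v, \ldots, v)$, which we call its \defn{symmetrization}. Symmetrization is an orthogonal projection, and it turns tensor products into products of forms.

\subsection{Border strength}

This is a direct consequence of the norm bound in Theorem~\ref{thm:uni}.

\begin{proof}[Proof of Theorem~\ref{thm:strength}]
The form $f$ lies in the image closure $X$ of the morphism that symmetrizes $\sum_{i=1}^r a_i \otimes b_i$, for some choice of the orders of the $a_i$ and $b_i$ in $\{1, \ldots, d-1\}$. We have $\ud(X)<d$. By Theorem~\ref{thm:uni}, we can write $f=\Theta(z)$ with $\|\Theta\| \le (2r)^c \|f\|$, where $z$ consists of at most $(2r)^c$ tensors of order less than $d$ and norm at most one.

Let $g_j$ be the symmetrization of $z_j$. Every product of the $g_j$ has norm at most one. Symmetrizing $f=\Theta(z)$ writes $f$ as a linear combination of such products, each with at least two factors, and the absolute values of the coefficients have sum at most $\|\Theta\|$. Group the products by their first factor. This gives $f=\sum_j g_j h_j$ with $\sum_j \|h_j\| \le \|\Theta\|$.
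\end{proof}

\subsection{Betti tables of restrictions}

Fix $m \ge 1$. For a tuple $f$ of forms of positive degree on $V$, let $\beta(f)$ be the graded Betti table of $\bC[V]/(f)$. Let $Y(f)$ be the Zariski closure of $\{f|_u : u \in V^m\}$ in the space of tuples of forms on $\bC^m$. This variety is irreducible. By generic freeness, the Betti table is constant on a dense open subset of it. We denote this generic value by $\beta(Y(f))$. The following lemma is standard.

\begin{lemma} \label{lem:betti}
If either $\beta(f)$ or $\beta(Y(f))$ has length less than $m$, then the two are equal.
\end{lemma}

\begin{proof}
We have $\beta(Y(f))=\beta(f|_u)$ for general $u$. If $\dim V \le m$, then a general $u$ spans $V$, and $\beta(f|_u)=\beta(f)$. So assume that $k=\dim V-m$ is positive.

Put $M=\bC[V]/(f)$. For linear forms $\ell_1, \ldots, \ell_k$, put $M_j=M/(\ell_1, \ldots, \ell_j)M$. For general $\ell_1, \ldots, \ell_k$, the Betti table of $M_k$ over $\bC[V]/(\ell_1, \ldots, \ell_k)$ is $\beta(Y(f))$. We can arrange in addition that each $\ell_j$ has a kernel of finite length on $M_{j-1}$, since this only asks $\ell_j$ to avoid the non-maximal associated primes of $M_{j-1}$. It suffices to show that $\ell_1, \ldots, \ell_k$ is a regular sequence on $M$. Note that $\ell_j$ is regular on $M_{j-1}$ as soon as $\depth M_{j-1}>0$.

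If $\beta(f)$ has length less than $m$, then $\depth M>k$ by the Auslander--Buchsbaum formula, and the claim follows by induction on $j$.

If $\beta(Y(f))$ has length less than $m$, then $\depth M_k>0$. We show that $\depth M_j>0$ implies $\depth M_{j-1}>0$. Let $H$ be the largest graded submodule of finite length in $M_{j-1}$. It maps to zero in $M_j$, so $H \subset \ell_j M_{j-1}$. If $\ell_j a \in H$ then $a \in H$, because the kernel of $\ell_j$ has finite length. Thus $H=\ell_j H$, and $H=0$ by Nakayama's lemma.
\end{proof}

\subsection{Systems of forms}

We finish by applying Theorem~\ref{thm:model}(b) to symmetric tensors.

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Apply Theorem~\ref{thm:model} to $f=(f_1, \ldots, f_s)$, with $m=d$ for part (a) and $m=\max(d,p+1)$ for part (b). Let $A=\bC[Z_1, \ldots, Z_R]$ have one variable $Z_j$ of degree $e_j$ for each entry of $\be$. Then $R$ satisfies the stated bound. Let $g_j \in S$ be the symmetrization of $z_j$, and map $A$ to $S$ by $Z_j \mapsto g_j$. Let $F_i \in A$ be obtained from $\Psi_i$ by replacing each monomial with the corresponding product of the $Z_j$. Then $F_i \mapsto f_i$. Symmetrizing Theorem~\ref{thm:model}(b) gives
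\begin{equation} \label{eq:Y}
Y(f)=\overline{\{F(\gamma)\}},
\end{equation}
where $\gamma$ runs over all tuples of forms on $\bC^m$ of degrees $e_1, \ldots, e_R$.

(a) Let $Q$ be a polynomial with $Q(f)=0$. Then $Q(f')=0$ for all $f' \in Y(f)$, so $Q(F(\gamma))=0$ for all $\gamma$. The value of $\gamma$ at a nonzero point of $\bC^m$ is an arbitrary point of $\bC^R$. Hence $Q(F)=0$, as required.

(b) Put $I=(f_1, \ldots, f_s)$ and $J=(F_1, \ldots, F_s)$. We first compare Betti tables. Take new variables $t_{j,a}$, for $j \le R$ and $a \le N$, and put
\begin{displaymath}
\gamma^{\circ}_j=\sum_{a=1}^N t_{j,a}^{e_j}, \qquad f^{\circ}=F(\gamma^{\circ}).
\end{displaymath}
The $\gamma_j^{\circ}$ form a regular sequence, so $\bC[t]$ is free over $A$. Hence $\beta(f^{\circ})$ is the Betti table of $A/J$. For $N$ large, every form of degree $e_j$ on $\bC^m$ is a sum of $N$ powers of linear forms, so every tuple $\gamma$ is a restriction of $\gamma^{\circ}$. By \eqref{eq:Y}, we get $Y(f^{\circ})=Y(f)$. Since $p<m$, two applications of Lemma~\ref{lem:betti} give
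\begin{displaymath}
\beta(f)=\beta(Y(f))=\beta(Y(f^{\circ}))=\beta(f^{\circ}).
\end{displaymath}
So $S/I$ and $A/J$ have the same Betti table. Their Hilbert series are therefore $K(q)/(1-q)^n$ and $K(q)/\prod_j (1-q^{e_j})$, with the same numerator $K(q)$.

Now put $E=(A/J) \otimes_{\bC} S$ and $\theta_j=Z_j-g_j$. Then $E/(\theta)=S/I$, and its Hilbert series is that of $E$ multiplied by $\prod_j (1-q^{e_j})$. This equality characterizes regular sequences of homogeneous elements \cite[Corollary~3.2]{stanley}, so $\theta$ is regular on $E$. The Koszul complex of $\theta$ on $A \otimes_{\bC} S$ is a free resolution of $S$ over $A$. Hence
\begin{displaymath}
\Tor_i^A(A/J,S)=H_i(\theta;E)=0 \qquad \text{for } i>0.
\end{displaymath}
The minimal free resolution of $A/J$ thus remains a resolution after tensoring with $S$. It remains minimal because $A \to S$ is graded.
\end{proof}

\end{document}
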